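\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\YY}{\mathcal Y}
\newcommand{\BK}{\mathsf K}
\newcommand{\BI}{\mathsf I}
\newcommand{\Ome}{\Omega}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stripes at every volume fraction]{Stripes at every volume fraction for the second order nonlocal perimeter in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the second order term in the expansion of the nonlocal perimeter with isotropic kernel $r^{-q}$ in two dimensions. We prove that there is $q_0<4$ such that, for $q>q_0$ and \emph{every} volume fraction, equally spaced stripes have least energy among all periodic configurations, and that no other configuration attains their energy. The same holds for the screened Ohta--Kawasaki energy near the critical surface tension. For $q<3$ the statement is false. For all $q\geq 2$, including the dipolar kernel of thin ferromagnetic films, we show that stripes are optimal at every volume fraction among configurations without contractible interfaces. The proofs use test functions built from parallel curves.
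\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

Nonlocal perimeters with concentrating kernels converge to the classical perimeter \cite{BBM,Da}. Kn\"upfer and Shi \cite{KS} computed the next term of this expansion as a $\Gamma$-limit. In the plane, and for the kernel $r^{-q}$ with $q\geq2$, it is
\begin{equation}\label{E}
 \EE_q(u)=2\pi\int_0^\infty\Big(c_u(r)-c_u(0)-rc_u'(0)\chi_{(0,1)}(r)\Big)r^{-q}\,dr .
\end{equation}
Here $\T$ is a flat two-dimensional torus, $u\in BV(\T;\{0,1\})$, and
\[
 c_u(r)=\fint_{\mathbb S^1}\fint_\T u(x)u(x+r\omega)\,dx\,d\omega
\]
is the symmetrized autocorrelation function. We denote the volume fraction by $\lam(u)=\fint_\T u$ and the perimeter per unit area by $p(u)=\fint_\T|\nabla u|$. By \cite[Section 2]{KS},
\begin{equation}\label{cu}
 c_u(0)=\lam(u),\qquad c_u'(0)=-\frac{p(u)}\pi,\qquad 0\le c_u(0)-c_u(r)\le\frac{p(u)}{\pi}r .
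\end{equation}
The energy $\EE_2$ describes thin ferromagnetic films with perpendicular anisotropy. Disks have finite energy exactly when $q<4$.

The basic question about \eqref{E} is which pattern minimizes it at a given volume fraction $\lam$. In \cite{KS}, stripes are compared with lattices of disks for $q=2$. Stripes are better near $\lam=\frac12$, and disks are better for small $\lam$. In this paper we compare stripes with all configurations, at all volume fractions.

A \emph{stripe pattern} with half-widths $h_+,h_->0$ is the characteristic function $S$ of a rotated and translated copy of
\[
 \{x\in\R^2:\dist(x_1,L\Z)<h_+\},\qquad L=2(h_++h_-).
\]
Its energy is evaluated on any torus on which it is periodic. We have $\lam(S)=2h_+/L$ and $p(S)=2/L$. Among stripe patterns with volume fraction $\lam$ there is a unique optimal period $L_q(\lam)$, with energy
\[
 e_q(\lam)=-\frac{4}{(q-1)L_q(\lam)};
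\]
see Lemma \ref{lem-stripes} for an explicit formula. Our main result solves the minimization problem for a range of exponents that includes kernels for which curved interfaces have finite energy.

\begin{theorem}[Stripes at every volume fraction]\label{thm-main}
There is $q_0\in[3,4)$ with the following property. Let $q>q_0$, let $\T$ be any flat torus, and let $u\in BV(\T;\{0,1\})$ have volume fraction $\lam\in(0,1)$. If $S$ is a stripe pattern with $\lam(S)=\lam$ and $p(S)=p(u)$, then
\begin{equation}\label{main}
 \EE_q(u)\ \ge\ \EE_q(S)\ \ge\ e_q(\lam).
\end{equation}
The first inequality is strict unless $u$ is a stripe pattern. In particular, $\EE_q(u)=e_q(\lam)$ if and only if $u$ is a stripe pattern of period $L_q(\lam)$.
\end{theorem}

Thus the minimizers are exactly the optimal stripes whenever these fit on the torus. On square tori of side $\ell\to\infty$, the minimal energy converges to $e_q(\lam)$. The exponent $q_0$ does not depend on $\lam$ or $\T$, so these models have no droplet phase, however dilute the minority phase is. Some restriction on $q$ is necessary:

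\begin{proposition}[Disks for small exponents]\label{prp-disks}
If $2\le q<3$ and $\lam>0$ is sufficiently small, then some lattice of disks with volume fraction $\lam$ has energy less than $e_q(\lam)$.
\end{proposition}

Our argument is not tied to power laws. Consider the screened Ohta--Kawasaki (or Yukawa) energy
\[
 \YY_\sigma(u)=\sigma p(u)+\fint_\T u\,(1-\Delta)^{-1}u\,dx ,
\]
whose critical surface tension is $\sigma=\frac12$.

\begin{theorem}[Screened Ohta--Kawasaki energy]\label{thm-yukawa}
There is $\sigma_0<\frac12$ such that for all $\sigma\in(\sigma_0,\frac12)$ and all $\lam\in(0,1)$ there is a stripe pattern $S$ with $\lam(S)=\lam$ and the following property. Every $u\in BV(\T;\{0,1\})$ with $\lam(u)=\lam$, on any flat torus, satisfies $\YY_\sigma(u)\ge\YY_\sigma(S)$. Equality holds only for rotated and translated copies of $S$.
\end{theorem}

We next turn to the kernels for which stripes can be beaten. We show that this requires a change of topology. Call $u=\chi_\Ome$ \emph{smooth} if $\partial\Ome$ is a finite disjoint union of smooth simple closed curves. A boundary curve that is contractible in $\T$ is a \emph{loop}, and $n(u)$ is the number of loops per unit area. We say that $u_j\to u$ \emph{strictly} if $u_j\to u$ in $L^1$ and $p(u_j)\to p(u)$. A configuration is \emph{loop-free} if it is a strict limit of smooth configurations without loops. For example, the image of a stripe pattern under any diffeomorphism of the torus is loop-free.

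\begin{theorem}[Configurations without loops]\label{thm-loopfree}
Let $u\in BV(\T;\{0,1\})$ have volume fraction $\lam\in(0,1)$.
\begin{enumerate}
\item[(i)] If $u$ is loop-free, then the conclusions of Theorem \ref{thm-main} hold for every $q\ge2$.
\item[(ii)] If $u$ is loop-free, then
\[
 p(u)^2\fint_\T(u-\lam)(-\Delta)^{-1}(u-\lam)\,dx\ \ge\ \frac{\lam^2(1-\lam)^2}{3},
\]
with equality for stripe patterns.
\item[(iii)] If $u$ is smooth, then
\[
 \EE_2(u)\ \ge\ e_2(\lam)-\frac{2\pi^2\ln2}{e}\,n(u).
\]
\end{enumerate}
\end{theorem}

For the dipolar energy and for the unscreened Ohta--Kawasaki energy, no zigzag, necking or labyrinthine deformation of stripes, of any size, therefore has less energy than the optimal stripes. By (iii), a dipolar pattern that improves on stripes by a fixed amount has a definite density of closed domain walls.

The proofs start from the fact that $-\EE_q$ is, up to a perimeter term, a positive superposition of the quantities
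\begin{equation}\label{tk}
 t_k(u)=\min_{v\in H^1(\T)}\FF_k(v,u),\qquad \FF_k(v,u)=\fint_\T k^{-2}|\nabla v|^2+(v-u)^2\,dx ,
\end{equation}
where $k>0$. A test function $v$ thus gives a \emph{lower} bound for the energy. We take the one-dimensional stripe profile and evaluate it at the distance to $\partial\Ome$. By the Gauss--Bonnet theorem, the resulting bound is exact up to one error term for each loop. For a loop of stripe size, this error is exponentially small when $k$ is large. A closed curve must bend, however, and we show that bending improves the bound by a multiple of $k^{-3}$. The outcome is an estimate for all $k$ at once, Proposition \ref{prp-key}, from which Theorems \ref{thm-main} and \ref{thm-yukawa} follow.

The constants $q_0$ and $\sigma_0$ are not explicit. The range $3\le q\le q_0$ remains open, and the method is two-dimensional.

\medskip
\textbf{Previous literature and related models.}
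In one dimension, periodicity of minimizers for general volume fractions was studied in \cite{GLL,FL}. In higher dimensions, exact stripe formation was first proved for models with cubic anisotropy \cite{GS,DR19}, and a volume constraint was included for such models in \cite{DR21}. For isotropic energies, Daneri and Runa \cite{DR24} obtained stripes near the critical coupling, without a volume constraint. Their exponents correspond to $q\ge4$, where the limit energy excludes curved interfaces.

Reggiani \cite{Re} recently proved that lamellae minimize the isotropic Ohta--Kawasaki and Yukawa energies in dimensions $2\le d\le7$ at equal volume fractions. His Fourier certificate is designed for a spectrum consisting of odd harmonics, which is special to $\lam=\frac12$. Earlier global results for the Ohta--Kawasaki energy concern weak interactions \cite{ST} or thin domains \cite{MoSt}; for local minimality see \cite{AFM}. To our knowledge, the ground states of an isotropic model of this type with finite bending energy had not been determined for all volume fractions.

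Test functions depending on the distance to the boundary are classical in spectral geometry \cite{PW}. They were used on both sides of a curve in \cite{Lo}. The function $Q$ in Lemma \ref{lem-island} is a $P$-function in the sense of Payne and Modica \cite{Mo}, and Lemma \ref{lem-bending} is an integral version of the theorem of Pestov and Ionin \cite{PI}. The appearance of the elastica energy in the near-critical Yukawa problem was established in \cite{MNS}.

\medskip
\textbf{Structure of paper.}
In Section \ref{sec-parallels} we decompose the energy and construct the test functions. In Section \ref{sec-proofs} we estimate the contribution of loops and prove the three theorems. Section \ref{sec-config} contains the computations for stripes and disks. A lemma on planar curves is proved in the appendix.

\medskip
\textbf{Notation.}
The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. The modified Bessel functions are $\BI_\nu$ and $\BK_\nu$. The length of a curve $\gam$ is $\ell(\gam)$, or simply $\ell$. Functions and sets on $\T$ are identified with their periodic lifts to $\R^2$. All statements above are invariant under $u\mapsto1-u$. We therefore assume $\lam\le\frac12$, and our stripe patterns always satisfy $h:=h_+\le h_-$.

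\section{Screened energies and parallel curves}\label{sec-parallels}

\subsection{Decomposition of the energy}

For a bounded set $D\subset\R^2$, let $T_k(D)$ be the minimum in \eqref{tk} with $u=\chi_D$ and with $\fint_\T$ replaced by $\int_{\R^2}$.

\begin{lemma}[Energy in terms of $t_k$]\label{lem-tk}
Let $u\in BV(\T;\{0,1\})$ and $k>0$.
\begin{enumerate}
\item[(i)] We have
\begin{align*}
 t_k(u)&=\lam(u)-k^2\fint_\T u\,(k^2-\Delta)^{-1}u\,dx\\
 &=\frac{k^2}{4\pi}\int_{\R^2}\BK_0(k|z|)\fint_\T|u(x+z)-u(x)|\,dx\,dz\\
 &=k^2\int_0^\infty\big(c_u(0)-c_u(r)\big)\BK_0(kr)\,r\,dr .
\end{align*}
In particular, $t_k$ is continuous in $L^1$.
\item[(ii)] If $\tilde u$ arises from $u$ by exchanging the two phases in an embedded topological disk $D\subset\T$, then $|\T|\,t_k(u)\le|\T|\,t_k(\tilde u)+T_k(D)$.
\item[(iii)] For $q\ge2$,
\[
 \EE_q(u)=\int_0^\infty\big(\sigma_kp(u)-t_k(u)\big)\,d\mu_q(k),
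\]
where
\[
 \sigma_k=\frac{k^2}\pi\int_0^1\BK_0(kr)r^2\,dr,\qquad d\mu_q=\frac{2^{2-q}\pi}{\Gamma(\frac{q+1}2)^2}\,k^{q-2}\,dk .
\]
In particular $d\mu_2=4\,dk$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{(i):} The minimizer in \eqref{tk} is $v=k^2(k^2-\Delta)^{-1}u$, and the minimum is $\fint u(1-v)$. The function $v$ is the convolution of $u$ with the probability density $\frac{k^2}{2\pi}\BK_0(k|\cdot|)$. This gives the three formulas.

\textit{(ii):} Apply the triangle inequality in the second formula of (i) and in its analogue for $T_k$.

\textit{(iii):} We have $\int_0^\infty k^q\BK_0(kr)\,dk=2^{q-1}\Gamma(\frac{q+1}2)^2r^{-q-1}$. Insert this into \eqref{E}. By \eqref{cu}, the bracket in \eqref{E} is nonnegative on $(0,1)$ and bounded on $(1,\infty)$, so the order of integration can be exchanged.
\end{proof}

\subsection{The stripe profile}

Fix a stripe pattern $S$ with half-widths $h=h_+\le h_-$. For $k>0$ and $s\ge0$ we set
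\begin{gather*}
 m=\frac1{\coth kh_++\coth kh_-},\qquad \alpha_\pm=\frac{m}{\sinh kh_\pm},\\
 f_\pm(s)=\alpha_\pm\cosh\big(k(h_\pm-s)_+\big),\qquad w_\pm=k^{-2}(f_\pm')^2+f_\pm^2-\alpha_\pm^2 .
\end{gather*}
Then
\begin{equation}\label{profile}
 f_+(0)+f_-(0)=1,\qquad f_\pm'(0)=-km,\qquad f_\pm^2-k^{-2}(f_\pm')^2=\alpha_\pm^2 .
\end{equation}
We also define
\[
 J_k=\int_0^\infty(w_++w_-)\,ds,\qquad \beta_k=2\pi\int_0^\infty s\,(w_--w_+)\,ds .
\]

\begin{lemma}[Properties of the profile]\label{lem-profile}\leavevmode
\begin{enumerate}
\item[(i)] $\frac12\tanh kh\le m\le\frac12(1-e^{-2kh})$ and $\alpha_-\le\alpha_+\le1/\cosh kh$.
\item[(ii)] $0\le w_\pm(s)\le2m^2e^{-2ks}$ and $2\pi\int_0^\infty sw_\pm\,ds=\pi(m^2k^{-2}-\alpha_\pm^2h_\pm^2)$.
\item[(iii)] $0\le\beta_k\le\pi\alpha_+^2h^2$.
\item[(iv)] $J_k=\frac mk-\alpha_+^2h_+-\alpha_-^2h_-\ge\frac1{2k}-C\frac{e^{-kh}}k$.
\item[(v)] $t_k(S)=\alpha_+^2\lam(S)+\alpha_-^2(1-\lam(S))+J_kp(S)=p(S)\,m/k$.
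\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) follows from $1\le\coth kh_-\le\coth kh$. By \eqref{profile} we have $w_\pm=2\alpha_\pm^2\sinh^2(k(h_\pm-s)_+)$. Integration gives (ii) and the identity in (iv). The functions $x/\sinh x$ and $x/\sinh^2x$ are decreasing, so that $\alpha_-h_-\le\alpha_+h_+$ and $\alpha_-^2h_-\le\alpha_+^2h_+$. Together with (i), this yields (iii) and the inequality in (iv).

For (v), let $\delta$ be the distance to the interfaces of $S$. Let $v=1-f_+(\delta)$ where $S=1$, and $v=f_-(\delta)$ where $S=0$. By \eqref{profile}, $v$ is of class $C^1$ and solves $-k^{-2}\Delta v+v=S$. Hence $t_k(S)=\FF_k(v,S)$, which is the claimed expression.
\end{proof}

\begin{definition}[Excess]
The excess of $u\in BV(\T;\{0,1\})$ relative to $S$ is
\[
 X_k(u)=\alpha_+^2\lam(u)+\alpha_-^2(1-\lam(u))+J_kp(u)-t_k(u).
\]
\end{definition}

The excess is continuous under strict convergence. If $\lam(u)=\lam(S)$, then
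\begin{equation}\label{X}
 X_k(u)=t_k(S)-t_k(u)+J_k\big(p(u)-p(S)\big).
\end{equation}

\subsection{Parallel curves}

\begin{lemma}[Parallel curves]\label{lem-parallel}
Let $w\ge0$ be a Borel function on $[0,\infty)$, let $\gam\subset\R^2$ be a smooth simple curve, and let $\delta=\dist(\cdot,\gam)$.
\begin{enumerate}
\item[(i)] If $\gam$ is closed, with length $\ell$ and interior $D$, then
\begin{align*}
 \int_Dw(\delta)\,dx&\le\int_0^\infty w(s)(\ell-2\pi s)_+\,ds,\\
 \int_{\R^2\setminus D}w(\delta)\,dx&\le\int_0^\infty w(s)(\ell+2\pi s)\,ds .
\end{align*}
\item[(ii)] Let $\gam$ be periodic under translation by $\xi\neq0$, with length $\ell$ per period, and let $w$ be bounded with compact support. Then each of the two sides $U$ of $\gam$ satisfies
\[
 \int_{U/\Z\xi}w(\delta)\,dx\le\ell\int_0^\infty w\,ds .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{(i):} By the theorem of Sz.-Nagy \cite{SzN} and Hartman \cite{Ha}, for almost every $s>0$ the set $\{\delta=s\}$ has length at most $(\ell-2\pi s)_+$ in $D$ and at most $\ell+2\pi s$ outside $D$. Apply the coarea formula.

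\textit{(ii):} Let $x\in\gam$ be extremal in the direction normal to $\xi$ that points into $U$. Close the arc from $x$ to $x+N\xi$ by three sides of a rectangle lying in $U$, and round off the corners. We take the height of the rectangle independent of $N$ and larger than $2\max\operatorname{spt}w$. Applying (i) to the resulting curve gives
\[
 N\int_{U/\Z\xi}w(\delta)\,dx+N|\xi|\int_0^\infty w\,ds\ \le\ N(\ell+|\xi|)\int_0^\infty w\,ds+O(1).
\]
Now let $N\to\infty$.
\end{proof}

Let $u=\chi_\Ome$ be smooth. Every loop bounds a disk in $\T$. We call the loop an \emph{outer loop} if $\Ome$ is adjacent to it from inside this disk, and a \emph{hole} otherwise. A Lipschitz function $f$ on $[0,\infty)$ is \emph{admissible} if $f(0)=f_+(0)$ and $\alpha_+\le f\le f_+$.

\begin{lemma}[Test functions]\label{lem-test}
Let $u=\chi_\Ome$ be smooth. Assign an admissible function $f_\gam$ to each boundary curve $\gam$, and set $w_\gam=k^{-2}(f_\gam')^2+f_\gam^2-\alpha_+^2$. Then there is $v\in H^1(\T)$ with $v=f_-(0)$ on $\partial\Ome$ and
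\begin{equation}\label{test}
 |\T|\,\FF_k(v,u)\le\alpha_+^2|\Ome|+\alpha_-^2|\T\setminus\Ome|+\sum_\gam W(\gam),
\end{equation}
where
\[
 W(\gam)=\int_0^\infty\begin{cases}
 (w_\gam+w_-)\,\ell\;ds&\text{if $\gam$ is not a loop,}\\
 \big(w_\gam(\ell-2\pi s)_++w_-(\ell+2\pi s)\big)\,ds&\text{if $\gam$ is an outer loop,}\\
 \big(w_-(\ell-2\pi s)_++w_\gam(\ell+2\pi s)\big)\,ds&\text{if $\gam$ is a hole.}
 \end{cases}
\]
The estimate is obtained separately on each component of $\Ome$ and of its complement.
\end{lemma}

\begin{proof}
We work with the lifts to $\R^2$, where each boundary curve separates the plane. Outside $\Ome$, let $v=f_-(\dist(\cdot,\partial\Ome))$. On a component $U$ of $\Ome$, let
\[
 1-v=\max_{\gam\subset\partial U}f_\gam(\dist(\cdot,\gam)).
\]
If $\partial\Ome$ is empty, we use the constants $\alpha_\pm$. The function $v$ is periodic and Lipschitz, and it equals $f_-(0)$ on $\partial\Ome$. Since $w_\gam\ge0$, almost everywhere in $U$ we have
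\[
 k^{-2}|\nabla v|^2+(v-1)^2\le\alpha_+^2+\sum_{\gam\subset\partial U}w_\gam(\dist(\cdot,\gam)).
\]
The analogous bound, with $\alpha_-$ and $w_-$, holds on each component of the complement. A component lies on one side of each of its boundary curves. We integrate over a period cell and unfold the sum over the lifts of each curve. Lemma \ref{lem-parallel} then gives \eqref{test}.
\end{proof}

\begin{proposition}[Comparison with stripes]\label{prp-compare}
Let $k>0$.
\begin{enumerate}
\item[(i)] If $u$ is smooth, then $X_k(u)\ge-\pi m^2k^{-2}n(u)$.
\item[(ii)] If $u$ is loop-free, then $X_k(u)\ge0$.
\item[(iii)] If $u$ is loop-free and nonconstant, and $X_k(u)=0$, then $u$ is a stripe pattern with half-widths $h_+,h_-$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{(i)--(ii):} Take $f_\gam=f_+$ for every $\gam$. If $\gam$ is not a loop, then $W(\gam)=J_k\ell$. For a loop, Lemma \ref{lem-profile}(ii) gives $W(\gam)\le J_k\ell+\pi m^2k^{-2}$. This proves (i), and (ii) follows by continuity.

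\textit{(iii):} Let $u_j\to u$ strictly, with $u_j$ smooth and without loops. Let $v_j$ be the test functions just used, and let $\bar v_j$ and $v$ be the minimizers in \eqref{tk} for $u_j$ and $u$. Then
\[
 \fint_\T k^{-2}|\nabla(v_j-\bar v_j)|^2+(v_j-\bar v_j)^2\,dx=\FF_k(v_j,u_j)-t_k(u_j)\le X_k(u_j)\to0 .
\]
Since $\bar v_j\to v$ in $H^1$, also $v_j\to v$ in $H^1$.

Set $v_*=f_-(0)$. Let $f:[-h_-,h_+]\to[\alpha_-,1-\alpha_+]$ be the increasing $C^1$ function given by $f(s)=1-f_+(s)$ for $s\ge0$ and $f(s)=f_-(-s)$ for $s\le0$. Almost everywhere we have $|\nabla v_j|=f'(f^{-1}(v_j))$ and $u_j=\chi_{\{v_j>v_*\}}$. The limit $v$ is of class $C^1$ by elliptic regularity. It takes values in the range of $f$ and satisfies $|\nabla v|=f'(f^{-1}(v))$. In particular $\nabla v\ne0$ on $\{v=v_*\}$, and $u=\chi_{\{v>v_*\}}$ almost everywhere.

Let $U\subset\R^2$ be a component of $\{v>v_*\}$. In $U$ we have $\Delta v=k^2(v-1)$, so $v$ is analytic there. On the nonempty open set $U\cap\{v<1-\alpha_+\}$, the function $\phi=f^{-1}(v)$ satisfies $|\nabla\phi|=1$ and
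\[
 f''(\phi)+f'(\phi)\Delta\phi=\Delta v=k^2(f(\phi)-1)=f''(\phi).
\]
Thus $\phi$ is harmonic with a gradient of unit length, and hence locally affine. By analyticity, $v=1-\alpha_+\cosh k(x\cdot\nu-a)$ throughout $U$, for a unit vector $\nu$ and some $a\in\R$. Since $v=v_*$ on $\partial U$, we get $U=\{|x\cdot\nu-a|<h_+\}$. In the same way, every component of $\{v<v_*\}$ is a strip of half-width $h_-$. These strips are disjoint and hence parallel. They alternate because $\nabla v\neq0$ on their boundaries.
\end{proof}

\section{Proof of the theorems}\label{sec-proofs}

\subsection{Estimates for loops}

In this subsection we normalize $h=h_+=1$. All constants are independent of $h_-\ge1$. We write
\[
 b(k)=\frac1{(1+k)^3},\qquad g(k)=\frac{e^{-k}}k ,
\]
and we fix a large absolute constant $k_0\ge10$. The following facts will be used repeatedly; the last two follow from Lemma \ref{lem-profile}.
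\begin{gather}
 b(k)\le Cg(k)\quad\text{for }k\le k_0,\label{bg}\\
 \alpha_+^2+\beta_k+\Big(\frac1{2k}-J_k\Big)\le Cg(k)\quad\text{for }k>0,\label{small}\\
 c\le f_+(s)-\alpha_+\le1,\quad ck\le-f_+'(s)\le k\quad\text{for }k\ge k_0,\ 0\le ks\le5.\label{layer}
\end{gather}
We treat three kinds of loops. In each case we gain a multiple of $cb(k)-Cg(k)$, with a factor that does not depend on $k$.

\begin{lemma}[Short loops]\label{lem-short}
Let $D\subset\R^2$ be a smooth Jordan domain with perimeter $\ell\le2\pi$. Then for all $k>0$,
\[
 J_k\ell-T_k(D)-\alpha_+^2|D|\ \ge\ \ell\,\big(cb(k)-Cg(k)\big).
\]
\end{lemma}

\begin{proof}
Let $R=\ell/2\pi\le1$ and $x=kR$. The minimizer for $T_k(B_R)$ is the radial function
\[
 V(r)=\begin{cases}1-x\BK_1(x)\BI_0(kr),& r\le R,\\ x\BI_1(x)\BK_0(kr),& r\ge R.\end{cases}
\]
Let $\delta=\dist(\cdot,\partial D)$, and use the test function equal to $V(R-\delta)$ in $D$ and to $V(R+\delta)$ outside $D$. Lemma \ref{lem-parallel}(i) gives
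\[
 T_k(D)\le T_k(B_R)=\frac\ell k\,x\BI_1(x)\BK_1(x).
\]
The function $1-2x\BI_1(x)\BK_1(x)$ is positive. Indeed, the whole-plane versions of Lemma \ref{lem-tk}(i) and \eqref{cu} give $T_k(B_R)<\ell/2k$, because $\int_0^\infty r^2\BK_0(r)\,dr=\frac\pi2$. The function tends to $1$ as $x\to0$, and it is asymptotic to $\frac38x^{-2}$ as $x\to\infty$ \cite[10.40.6]{DLMF}. It is therefore at least $c(1+x)^{-2}$. Since $x\le k$, we obtain $\ell/2k-T_k(D)\ge c\,\ell\,b(k)$. The claim follows from \eqref{small} and $|D|\le\ell^2/4\pi\le\ell/2$.
\end{proof}

\begin{lemma}[Holes]\label{lem-hole}
Let $\gam$ be a hole of length $\ell>2\pi$. For every $k>0$ there is an admissible $f_\gam$ such that
\[
 W(\gam)\le J_k\ell-\beta_k-\frac1\ell\big(cb(k)-Cg(k)\big).
\]
\end{lemma}

\begin{proof}
Let $R=\ell/2\pi>1$. For $f_\gam=f_+$ we have
\[
 W(\gam)=J_k\ell-\beta_k+2\pi\int_R^\infty(s-R)w_-\,ds .
\]
By Lemma \ref{lem-profile}(i),(ii), the last term is at most
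\[
 \pi m^2k^{-2}e^{-2kR}\le\pi e^{-2kR}\le\frac{\pi}{R}\,g(k).
\]
In view of \eqref{bg}, this proves the lemma for $k\le k_0$.

For $k\ge k_0$, let $f_\gam=f_+-\epsilon\eta$ with $\eta(s)=\sin(\pi ks)\chi_{(0,1/k)}(s)$. By \eqref{layer}, this function is admissible for $0\le\epsilon\le c$. We integrate by parts and use $f_+''=k^2f_+$ on the support of $\eta$. The resulting change of $W(\gam)$ is
\[
 \frac{4\pi\epsilon}{k^2}\int_0^{1/k}f_+'\eta\,ds+\epsilon^2\int_0^{1/k}\big(k^{-2}(\eta')^2+\eta^2\big)(\ell+2\pi s)\,ds\ \le\ -\frac{c\epsilon}{k^2}+\frac{C\epsilon^2\ell}k .
\]
Taking for $\epsilon$ a small multiple of $1/(k\ell)$, we gain $c/(k^3\ell)$.
\end{proof}

The main case is that of a simply connected component of $\Ome$. Its boundary may be arbitrarily long, while its error $\beta_k$ does not decrease with the length. We therefore need a gain that depends on the inradius only.

\begin{lemma}[Islands]\label{lem-island}
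Let $U\subset\R^2$ be a smooth Jordan domain with perimeter $\ell>2\pi$ and inradius $r$. Let $z$ solve $\Delta z=k^2z$ in $U$ with $z=f_+(0)$ on $\partial U$, and set
\[
 G_k(U)=\alpha_+^2|U|+\int_0^1w_+(s)(\ell-2\pi s)\,ds-\int_Uk^{-2}|\nabla z|^2+z^2\,dx .
\]
Then for all $k>0$,
\[
 G_k(U)-\beta_k\ \ge\ \frac1{\max\{r,1\}}\big(cb(k)-Cg(k)\big).
\]
\end{lemma}

\begin{proof}
Let $\delta=\dist(\cdot,\partial U)$ and $F=f_+(\delta)$. Since $F-z\in H^1_0(U)$, we have $G_k(U)=G'+G''$ with
\begin{align*}
 G'&=\int_0^1w_+(s)(\ell-2\pi s)\,ds-\int_Uw_+(\delta)\,dx,\\
 G''&=\int_Uk^{-2}|\nabla(F-z)|^2+(F-z)^2\,dx .
\end{align*}
Both terms are nonnegative, the first one by Lemma \ref{lem-parallel}(i). By the maximum principle, $0\le z\le f_+(0)\le1$.

\medskip
\textit{Step 1: If $r\ge6$ and $kr\ge k_0$, then $G_k(U)\ge2\beta_k$.} We may assume $B_r(0)\subset U$. In $B_{r/2}(0)$ we have $F=\alpha_+$. Comparing $z$ with the radial solution in $B_r(0)$, we find that in $B_{r/2}(0)$
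\[
 z\le\alpha_+\cosh k\;\frac{\BI_0(kr/2)}{\BI_0(kr)}\le C\alpha_+e^{k-kr/2}\le C\alpha_+e^{-kr/3}\le\frac{\alpha_+}2 ,
\]
provided $k_0$ is large. Hence $G''\ge\pi r^2\alpha_+^2/16\ge2\pi\alpha_+^2\ge2\beta_k$.

\medskip
\textit{Step 2: If $k\ge k_0$, then $G_k(U)\ge c\,k^{-3}/\max\{r,1\}$.} We dilate $U$ by the factor $k$, and keep the names $U$, $z$, $F$, $\delta$ during this step. Now $\Delta z=z$, the inradius is $kr$, and the perimeter is at least $20\pi$. The quantities $G'$ and $G''$ are multiplied by $k^2$. Set $\tilde G=k^2G_k(U)$. It suffices to show that
\begin{equation}\label{goal}
 \tilde G\ge\frac c{kr}\qquad\text{whenever }\tilde G\le\epsilon_0,
\end{equation}
for a small absolute constant $\epsilon_0$.

We first note that $kr\ge4$. Otherwise no point of $U$ has $\delta\ge4$. Applying Lemma \ref{lem-parallel}(i) only to the levels below $4$, we see that the levels in $(4,5)$ contribute at least $c$ to $k^2G'$, by \eqref{layer}. This is excluded if $\epsilon_0$ is small.

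Write $F=\Phi(\delta)$. By \eqref{layer}, $\Phi$ and $-\Phi'$ lie between positive absolute constants on $[0,5]$. By interior estimates, the derivatives of $z$ up to order three are bounded by $C$ on $\{\delta\ge\frac14\}$. Hence $z-F$ and $|\nabla z|-|\Phi'(\delta)|$ have bounded Lipschitz constants there. Their $L^2$ norms are at most $\epsilon_0^{1/2}$, so they are uniformly small on
\[
 A=\{\tfrac12\le\delta\le4\}.
\]
It follows that $|\nabla z|\ge c$ on $A$, and that the set $\{z=\Phi(2)\}\cap\{1\le\delta\le3\}$ is nonempty and contained in $\{\frac32\le\delta\le\frac52\}$. This set is therefore a union of smooth simple closed curves. Let $\Gamma$ be one of them, with curvature $\kappa$. Since $U$ is simply connected, the interior of $\Gamma$ lies in $U$ and has inradius at most $kr$. Lemma \ref{lem-bending} gives
\begin{equation}\label{bend-below}
 \int_\Gamma\kappa^2\,ds\ge\frac c{kr}.
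\end{equation}

To bound the same integral from above, consider
\[
 Q=z^2-|\nabla z|^2-\alpha_+^2 .
\]
By \eqref{profile}, $F^2-|\nabla F|^2=\alpha_+^2$ almost everywhere. Thus $|Q|\le C(|z-F|+|\nabla z-\nabla F|)$ on $A$, and
\begin{equation}\label{Q}
 \int_AQ^2\,dx\le C\tilde G .
\end{equation}
Let $\vartheta$ be a local choice of the angle of $\nabla z$. Using $z=\Delta z$, we compute
\[
 \nabla Q=2\big(\Delta z\,\mathrm{Id}-D^2z\big)\nabla z=2|\nabla z|^2\,(\partial_2\vartheta,-\partial_1\vartheta).
\]
This identity has two consequences. First, $\kappa$ is up to sign the tangential derivative of $\vartheta$, so $|\kappa|\le C|\nabla Q|$ on $\Gamma$. Second, $Q$ solves the linear equation
\[
 \operatorname{div}\big(|\nabla z|^{-2}\nabla Q\big)=0\qquad\text{in the interior of }A .
\]
Its coefficient is bounded above and below and has bounded first and second derivatives. For $x\in\Gamma$ we have $B_1(x)\subset A$, and the interior gradient estimate yields
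\[
 \kappa(x)^2\le C\int_{B_1(x)}Q^2\,dy .
\]
The curve $\Gamma$ lies in a level set of $z$, with $|\nabla z|\ge c$ and $|D^2z|\le C$ nearby. So its length in any unit disk is at most $C$. Integrating over $\Gamma$ and using \eqref{Q}, we obtain $\int_\Gamma\kappa^2\le C\tilde G$. Together with \eqref{bend-below}, this proves \eqref{goal}.

\medskip
\textit{Step 3: Conclusion.} By Step 2 and \eqref{bg}, for all $k>0$ we have
\begin{equation}\label{Gk}
 G_k(U)\ge\frac{cb(k)-Cg(k)}{\max\{r,1\}} .
\end{equation}
If $r\le6$, the lemma follows from \eqref{Gk} and \eqref{small}. Let $r>6$. If $kr\le k_0$, then $\beta_k\le\pi\le Cg(k)/r$. If $kr\ge k_0$, then $\beta_k\le\frac12G_k(U)$ by Step 1. In both cases $G_k(U)-\beta_k\ge\frac12G_k(U)-Cg(k)/r$, and we conclude by \eqref{Gk}.
\end{proof}

\subsection{The main estimate}

\begin{proposition}[Lower bound for the excess]\label{prp-key}
There is an absolute constant $C_0\geq1$ with the following property. For every stripe pattern $S$ with $h=h_+\le h_-$ and every $u\in BV(\T;\{0,1\})$, there is $\Theta\in[0,\infty)$ such that
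\begin{equation}\label{key}
 X_k(u)\ \ge\ \Theta\Big(\frac1{(1+kh)^3}-C_0\frac{e^{-kh}}{kh}\Big)\qquad\text{for all }k>0 .
\end{equation}
Moreover, $\Theta$ can be chosen positive unless $u$ is loop-free.
\end{proposition}

\begin{proof}
By scaling we may assume $h=1$.

\medskip
\textit{Step 1: Smooth configurations.} Call a loop \emph{short} if $\ell\le2\pi$. For each short loop, exchange the two phases in the disk that it bounds. This produces a smooth configuration $\tilde u=\chi_{\tilde\Ome}$ whose boundary consists of the remaining curves. Each exchange alters the volume by at most the area of the disk. By Lemma \ref{lem-tk}(ii), the inequality $\alpha_-\le\alpha_+$ and Lemma \ref{lem-short},
\begin{equation}\label{remove}
 |\T|X_k(u)\ge|\T|X_k(\tilde u)+\big(cb(k)-Cg(k)\big)\sum_{\gam\text{ short}}\ell(\gam).
\end{equation}

We apply Lemma \ref{lem-test} to $\tilde u$. For holes we choose $f_\gam$ as in Lemma \ref{lem-hole}, and for all other curves we take $f_\gam=f_+$. Then $W(\gam)=J_k\ell$ if $\gam$ is not a loop. For an outer loop we have $W(\gam)=J_k\ell+\beta_k$, because $\ell>2\pi$ and $w_+$ is supported in $[0,1]$.

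Call a component of $\tilde\Ome$ an \emph{island} if it is a topological disk. On each island $U$ we replace the test function by $1-z$, with $z$ as in Lemma \ref{lem-island}. The boundary values are unchanged, and the bound \eqref{test} improves by $G_k(U)$. An outer loop that does not bound an island belongs to a component that has a hole, and different components have different holes. Hence
\[
 \#\{\text{outer loops}\}-\#\{\text{holes}\}\le\#\{\text{islands}\}.
\]
Since $\beta_k\ge0$, it follows that
\[
 |\T|X_k(\tilde u)\ge\big(cb(k)-Cg(k)\big)\sum_{\gam\text{ hole}}\frac1{\ell(\gam)}+\sum_{U\text{ island}}\big(G_k(U)-\beta_k\big).
\]
Together with \eqref{remove} and Lemma \ref{lem-island}, this gives \eqref{key} with
\begin{equation}\label{Theta}
 \Theta(u)=\frac c{|\T|}\Big(\sum_{\gam\text{ short}}\ell(\gam)+\sum_{\gam\text{ hole}}\frac1{\ell(\gam)}+\sum_{U\text{ island}}\frac1{\max\{r(U),1\}}\Big).
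\end{equation}
Here holes and islands are those of $\tilde u$, and $r(U)$ is the inradius.

\medskip
\textit{Step 2: General configurations.} Choose smooth $u_j\to u$ strictly, for instance suitable level sets of mollifications of $u$ (cf.\ \cite[Theorem 3.42]{AFP}). Then $X_k(u_j)\to X_k(u)$ for every $k$. The bracket in \eqref{key} is positive for some $k$, so the numbers $\Theta(u_j)$ are bounded. Along a subsequence they converge to some $\Theta$, and \eqref{key} follows.

Suppose that $\Theta=0$. Then the total length of the short loops of $u_j$ tends to zero, and so does the area they enclose. Hence $\tilde u_j\to u$ strictly. The perimeters are bounded, so each hole or island of $\tilde u_j$ contributes a fixed positive amount to \eqref{Theta}. For large $j$ there are therefore none. An innermost loop would be a hole or bound an island, so $\tilde u_j$ has no loops. Thus $u$ is loop-free.
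\end{proof}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-yukawa}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $S$ have the same volume fraction and perimeter density as $u$. By Lemma \ref{lem-tk}(iii) and \eqref{X},
\begin{equation}\label{diff}
 \EE_q(u)-\EE_q(S)=\int_0^\infty X_k(u)\,d\mu_q(k).
\end{equation}
We insert \eqref{key} and substitute $kh$ for $k$. The integral of the bracket in \eqref{key} is then a positive multiple of
\[
 \int_0^\infty\frac{k^{q-2}}{(1+k)^3}\,dk-C_0\,\Gamma(q-2).
\]
For $3\le q<4$, the first term is at least $\frac1{8(4-q)}$, while $\Gamma(q-2)\le1$. For $q\ge4$ the first term is infinite. So the expression is positive for all
\[
 q>q_0:=4-\frac1{8C_0}.
\]
This proves $\EE_q(u)\ge\EE_q(S)$.

If equality holds, then $\Theta=0$, so $u$ is loop-free. By Proposition \ref{prp-compare}(ii) and \eqref{diff}, we have $X_k(u)=0$ for almost every $k$. By Proposition \ref{prp-compare}(iii), $u$ is a stripe pattern. The remaining assertions follow from Lemma \ref{lem-stripes}.
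\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-yukawa}]
Choose $h_0$ such that the bracket in \eqref{key} is positive whenever $kh\ge h_0$, and set $\sigma_0=\frac12(1-e^{-2h_0})$. Let $\sigma\in(\sigma_0,\frac12)$ and $\lam\le\frac12$. Consider $J_1$ for the stripe pattern with $h_+=h$ and $h_-=h(1-\lam)/\lam$. It is continuous in $h$. By Lemma \ref{lem-profile}(i),(iv), it is at most $\sigma_0$ for $h=h_0$, and it tends to $\frac12$ as $h\to\infty$. Hence $J_1=\sigma$ for some $h>h_0$. Let $S$ be the corresponding pattern.

By Lemma \ref{lem-tk}(i) we have $\YY_\sigma(u)=\sigma p(u)+\lam-t_1(u)$. So \eqref{X} and \eqref{key} give
\[
 \YY_\sigma(u)-\YY_\sigma(S)=X_1(u)\ge0 .
\]
In case of equality $\Theta=0$, so $u$ is loop-free and Proposition \ref{prp-compare}(iii) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm-loopfree}}

\begin{proof}[Proof of Theorem \ref{thm-loopfree}]
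\textit{(i):} Combine \eqref{diff} with Proposition \ref{prp-compare}(ii),(iii) and Lemma \ref{lem-stripes}.

\textit{(ii):} For the same pattern $S$ we have $t_k(u)\le t_k(S)$ for all $k>0$. By Lemma \ref{lem-tk}(i),
\[
 t_k(u)=\lam(1-\lam)-k^2\fint_\T(u-\lam)(k^2-\Delta)^{-1}(u-\lam)\,dx .
\]
Letting $k\to0$, we see that the integral in (ii) is at least its value for $S$. That value is $L^2\lam^2(1-\lam)^2/12$, where $L=2/p(u)$.

\textit{(iii):} Now let $S$ be the stripe pattern that is optimal for $\EE_2$. Denote by $S_p$ the pattern with volume fraction $\lam$ and perimeter density $p$. Differentiating $t_k(S_p)=pm/k$, with $h_+=\lam/p$ and $h_-=(1-\lam)/p$, gives $\partial_pt_k(S_p)=J_k$. The function $\sigma_k-J_k$ is bounded and decays exponentially in $k$, locally uniformly in $p$. Hence the optimality of $S$ implies
\[
 \int_0^\infty(\sigma_k-J_k)\,d\mu_2=0 .
\]
By Lemma \ref{lem-tk}(iii) and \eqref{X}, identity \eqref{diff} therefore holds for this $S$ as well, whatever the perimeter of $u$. Proposition \ref{prp-compare}(i) and Lemma \ref{lem-profile}(i) yield
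\[
 \EE_2(u)-e_2(\lam)\ge-\pi\,n(u)\int_0^\infty\frac{(1-e^{-2kh})^2}{k^2}\,dk=-4\pi h\ln2\;n(u).
\]
Finally, $2h=\lam L_2(\lam)\le\pi/e$ for $\lam\le\frac12$, by Lemma \ref{lem-stripes}.
\end{proof}

\section{Stripes and disks configurations}\label{sec-config}

For $j>-1$, $q>2$ and $\lam\in(0,1)$, we set
\begin{align*}
 A_j&=\int_0^{2\pi}|\cos\theta|^j\,d\theta=2\sqrt\pi\,\frac{\Gamma(\frac{j+1}2)}{\Gamma(\frac j2+1)},\\
 Z_q(\lam)&=\sum_{i=0}^\infty\Big((i+\lam)^{2-q}+(i+1-\lam)^{2-q}-2(i+1)^{2-q}\Big).
\end{align*}
The series converges and has positive terms. For $q>2$ we can write
\begin{equation}\label{split}
 \EE_q(u)=2\pi\int_0^\infty\big(c_u(r)-c_u(0)-rc_u'(0)\big)r^{-q}\,dr-\frac{2p(u)}{q-2}.
\end{equation}
We also use the identity
\begin{equation}\label{ramp}
 \int_0^\infty(r-a)_+r^{-q}\,dr=\frac{a^{2-q}}{(q-1)(q-2)}\qquad\text{for }a>0 .
\end{equation}

\begin{lemma}[Energy of stripes]\label{lem-stripes}
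For $q>2$, a stripe pattern $S$ with volume fraction $\lam$ and period $L$ has energy
\[
 \EE_q(S)=\frac{A_{q-1}Z_q(\lam)}{(q-1)(q-2)}L^{1-q}-\frac4{(q-2)L}.
\]
For $q\ge2$ the optimal period is unique and is given by
\[
 L_q(\lam)=\Big(\frac{A_{q-1}Z_q(\lam)}4\Big)^{\frac1{q-2}}\quad(q>2),\qquad L_2(\lam)=\frac{2\pi}{e\sin\pi\lam}.
\]
The minimal energy is $e_q(\lam)=-4/((q-1)L_q(\lam))$.
\end{lemma}

\begin{proof}
The case $q=2$ is computed in \cite[Section 4]{KS}. Let $q>2$. We have $c_S(r)=\fint_0^{2\pi}\rho(r|\cos\theta|)\,d\theta$, where the one-dimensional autocorrelation function $\rho$ satisfies, for $x\ge0$,
\begin{multline*}
 \rho(x)-\rho(0)-x\rho'(0)\\
 =\frac1L\sum_{i=0}^\infty\Big((x-(i+\lam)L)_++(x-(i+1-\lam)L)_+-2(x-(i+1)L)_+\Big).
\end{multline*}
Each summand is nonnegative. The formula for $\EE_q(S)$ follows from \eqref{split} and \eqref{ramp}, and it remains to minimize in $L$.
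\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-disks}]
For $q=2$ see \cite[Section 4]{KS}. Let $2<q<3$, and let $a=\lam L_q(\lam)$ be the optimal stripe width. As $\lam\to0$ we have $\lam^{q-2}Z_q(\lam)\to1$, so $a$ has a positive limit.

Let $u$ be a square lattice of disks of radius $a$ with volume fraction $\lam$. It has the same perimeter density $2\lam/a$ as the optimal stripes. Different disks contribute to $c_u(r)$ only for $r\ge c\,a\lam^{-1/2}$, and by at most $\lam$. Their contribution to the energy is therefore $o(\lam)$. For a single disk we slice into chords and apply \eqref{ramp}. This gives
\[
 \EE_q(u)-e_q(\lam)=\frac{\lam\,a^{1-q}}{(q-1)(q-2)}\Big(2^{2-q}A_{3-q}-A_{q-1}\Big)+o(\lam).
\]
To determine the sign, put $\tau=q-2\in(0,1)$ and
\[
 \psi(\tau)=\ln A_{1-\tau}-\ln A_{1+\tau}-\tau\ln2 .
\]
We have $\psi(0)=0$, and $\psi(1)=0$ because $A_0=2\pi$ and $A_2=\pi$. The function
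\[
 \frac{d^2}{dj^2}\ln A_j=\sum_{i=0}^\infty\Big(\frac1{(j+1+2i)^2}-\frac1{(j+2+2i)^2}\Big)
\]
is strictly decreasing in $j$, so $\psi$ is strictly convex on $(0,1)$. Hence $\psi<0$ there, which proves the claim.
\end{proof}

\begin{remark}[The threshold exponent]
For $q=3$, a single disk and a single stripe have the same optimal energy per unit area of the minority phase. This suggests that Theorem \ref{thm-main} holds with $q_0=3$. Our argument does not reach this value, since Lemma \ref{lem-island} captures only a fraction of the bending energy.
\end{remark}

\appendix

\section{Bending energy and inradius}

\begin{lemma}[Thin domains must bend]\label{lem-bending}
Let $\Gamma\subset\R^2$ be a smooth simple closed curve whose interior has inradius at most $r$. Then $\int_\Gamma\kappa^2\,ds\ge10^{-7}/r$.
\end{lemma}

\begin{proof}
By scaling, let $r=1$, and suppose that $\int_\Gamma\kappa^2<10^{-7}$. We parametrize $\Gamma$ by arclength as $x(s)$, with unit tangent $\tau(s)\in\mathbb C$. By the Cauchy--Schwarz inequality, $\tau$ turns by less than $\frac1{200}$ along any arc of length $200$.

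We claim that the tangent lines at $x(s)$ and $x(s')$ make an angle less than $\pi/10$ whenever $|x(s)-x(s')|\le4$. Suppose not. For $|t|,|t'|\le100$, the equation $x(s+t)=x(s'+t')$ can be written as
\[
 t\,\tau(s)-t'\,\tau(s')=x(s')-x(s)+\zeta(t,t'),
\]
where $\zeta$ is continuous and $|\zeta|\le1$. Inverting the linear map on the left defines a continuous map from $[-100,100]^2$ into itself, since $5/\sin\frac\pi{10}<17$. By Brouwer's theorem it has a fixed point, so the two arcs meet. As $\Gamma$ is simple, they have the same tangent at the common point. The angle between $\tau(s)$ and $\tau(s')$ is then less than $\frac1{100}$, a contradiction.

Now consider the continuous function
\[
 N(y)=\int_\Gamma\big(2-|y-x(s)|\big)_+\,\tau(s)^2\,ds\ \in\mathbb C .
\]
If $y$ lies in the closed interior of $\Gamma$, then $\dist(y,\Gamma)\le1$, so the weight does not vanish identically. By the claim, the values of $\tau^2$ that contribute to $N(y)$ differ pairwise by an angle less than $\pi/5$. Hence $N$ has no zero in the closed interior. For the same reason, $N(x(s))$ makes an angle at most $\pi/5$ with $\tau(s)^2$. By the theorem of turning tangents, $N$ has winding number $\pm2$ along $\Gamma$. This is impossible for a function without zeros on a closed topological disk.
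\end{proof}

\end{document}
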